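# Mirror symmetry of the multiplicative regular centralizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a complex semisimple group $G$, we prove that the wrapped Fukaya category of the regular centralizer $J^G_{G^{\rm sc}}$, with its Weinstein structure as an affine variety, is equivalent to coherent sheaves on the regular centralizer of $G^\vee$. This removes the hypothesis from a theorem of Jin and Yun. We also prove their conjectures that the affine Toda system is a hyperkähler rotation of $J^G_{G^{\rm sc}}$ and satisfies P=W.

## 1. Introduction

### 1.1. The affine Toda system and its mirror

Let $G$ be a complex reductive group of rank $r$, with Langlands dual $G^\vee$. Jin and Yun [JY] attach to $G$ the *affine Toda system* $\mathcal M_G$, a moduli space of Higgs bundles on $\mathbb P^1$ with wild poles at $0$ and $\infty$. It is smooth of dimension $2r$, with an algebraic symplectic form $\omega_{\rm alg}$ and a proper Hitchin map $f:\mathcal M_G\to\mathcal A$.

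Let $\mathcal M_G^\circ$ be its neutral component. Let $J^{H'}_H$ be the group scheme of centralizers in $H'$ of regular classes of $H$ [JY, §3.1]. We write $\mathcal W$ for the split-closed derived wrapped Fukaya category over $\mathbb C$.

**1.1.1. Theorem** ([JY, Theorem 3.2.1]). *For the primitives of $\operatorname{Re}\omega_{\rm alg}$ constructed in [JY, §5], there is an equivalence $\mathcal W(\mathcal M^\circ_G)\simeq{\rm Coh}(J^{G^{\vee,\rm ad}}_{G^\vee})$.*

This compares a Dolbeault space with a Betti space. For semisimple $G$, the Betti counterpart of $\mathcal M_G^\circ$ is the smooth affine variety
$$X_G=J^G_{G^{\rm sc}}=\{(x,y)\in\Sigma\times G:\ yxy^{-1}=x\},$$
where $\Sigma\subset G^{\rm sc}$ is a Steinberg section. It is a (twisted) multiplicative Coulomb branch.

Jin and Yun conjecture that $X_G$ is a hyperkähler rotation of $\mathcal M_G^\circ$. Assuming this, they obtain mirror symmetry for $X_G$, with the symplectic structure transported from $\mathcal M_G^\circ$ [JY, Theorem 1.4.2]. They also predict that the category of the whole of $\mathcal M_G$ embeds in coherent sheaves on a stack $\mathcal C_{G^\vee}$ of Stokes data [JY, §3.3].

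### 1.2. Main results

**1.2.1. Mirror symmetry.** A smooth affine variety has a Weinstein structure, canonical up to deformation, given by the squared norm in an affine embedding. We use this structure on $X_G$.

**1.2.2. Theorem** (Mirror Theorem).

1. *For every semisimple $G$, there is an equivalence*
$$\mathcal W(J^G_{G^{\rm sc}})\simeq{\rm Coh}(J^{G^{\vee,\rm ad}}_{G^\vee}).$$
2. *For every reductive $G$, there is an equivalence $\mathcal W(\mathcal M_G)\simeq{\rm Coh}(\mathcal C_{G^\vee})$.*

Part (1) is the main assertion. It is unconditional, and its left side depends only on the algebraic variety $X_G$. Part (2) is a short consequence of Theorem 1.1.1. Both parts use that theorem, which we do not reprove.

**1.2.3. Hyperkähler rotation.** The first two parts of the next theorem prove [JY, Conjecture 1.2.5(1)]. The third allows us to compare Liouville structures.

**1.2.4. Theorem.** *For semisimple $G$, the manifold $\mathcal M_G^\circ$ has a hyperkähler structure $(\mathsf I,\mathsf J,\mathsf K)$ such that:*

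1. *$\mathsf I$ is the given complex structure and $\omega_{\mathsf J}+i\omega_{\mathsf K}=\omega_{\rm alg}$;*
2. *$(\mathcal M^\circ_G,\mathsf J)$ is biholomorphic to $X_G$;*
3. *$\omega_{\mathsf J}=dd^c_{\mathsf J}E$ for a proper function $E$ that is bounded below.*

We do not address completeness of the metric.

**1.2.5. P=W.** Let $P_\bullet$ be the perverse filtration of $f$, normalized to lie in degrees $0,\dots,2r$. Let $W_\bullet$ be the weight filtration of $X_G$. For almost simple $G$, let $\tilde I$ index the affine simple roots. For a character $c=(c_i)_{i\in\tilde I}$ of $\mathbb Z^{\tilde I}/\mathbb X_*(T)$, put $k(c)=\#\{i:c_i\ne1\}$.

**1.2.6. Theorem.** *For semisimple $G$, the diffeomorphism of Theorem 1.2.4 gives*
$$P_iH^*(\mathcal M^\circ_G,\mathbb Q)=W_{2i}H^*(X_G,\mathbb Q)=W_{2i+1}H^*(X_G,\mathbb Q).$$
*For almost simple $G$, the complex cohomology has a basis indexed by pairs $(c,j)$ with $0\le j\le r-k(c)$. The element $(c,j)$ has degree $2k(c)+2j$ and weight $2k(c)+4j$.*

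This proves [JY, Conjecture 1.2.5(2)], with the perversities predicted in [JY, Conjecture 4.2.9].

### 1.3. Connection with earlier work

In rank one our spaces are those of Painlevé III$(D_8)$, up to a double cover. For the Painlevé spaces, see Szabó [Sz] for P=W and Beimler, Hu, Olsen and Shende [BHOS] for mirror symmetry. The P=W conjecture originates in [dCHM]. For compact curves and ${\rm GL}_n$ it is proved in [MS, HMMS]; see [Su] for reductive groups. Our argument does not use these results.

Hyperkähler metrics on wild Hitchin spaces go back to Biquard and Boalch [BB]; see Huang and Sun [HuS] for principal bundles. Our poles are ramified, and we need to control a Kähler potential, so we give a direct construction by the methods of Hitchin, Donaldson and Simpson. The norm of the Higgs field as a potential is due to Hitchin [Hi]. Renormalized versions appear in [FN]. That Stokes data of Toda type lie in a Steinberg section, and form the regular centralizer, appears in Guest and Ho [GH1, GH2] and in [JY, §3.3].

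Symplectomorphism invariance of wrapped Fukaya categories is the subject of Hu and Shende [HS]. Proposition 6.1.1 is a statement of the same kind, for which we include a proof.

### 1.4. Proof sketch

At each end of the cylinder $\mathbb C^*$, the model Higgs field lies in a Cartan subalgebra whose monodromy is a Coxeter element. Such an element has no fixed vector, so the relevant Laplacian has a spectral gap. This lets us solve Hitchin's equations in §2 and identify both complex structures in §§2–3.

In §4 we show that the renormalized energy is at least of order $\ell^2\log\ell$, where $\ell$ is the size of the Hitchin invariants. Its properness gives the Mirror Theorem in §6.

For P=W, we vary the leading term at $0$. The monodromy splits the cohomology into eigenspaces, each of which is a single Lefschetz string. In §5 we compute both filtrations on each string.

## 2. The space $\mathcal M_G$ as a hyperkähler quotient

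In this section we construct a moduli space $\mathcal N$ of solutions of Hitchin's equations and identify it with $\mathcal M_G$. Until §6, the group $G$ is almost simple and simply connected, with Coxeter number $h$. We write $\mathcal M=\mathcal M_G$ and $X=X_G$; both are connected. Other notation follows [JY, §2].

### 2.1. Hitchin's equations on the cylinder

**2.1.1. Group-theoretic data.** Embed $G\subset{\rm GL}_N$ so that $G$ and $T$ are stable under the Hermitian adjoint $*$. Put $K=G\cap{\rm U}(N)$, and identify $\mathfrak g^*=\mathfrak g$ by the trace form.

Write $t=e^w$, $w=s+i\theta$ and ${\rm Cyl}=\mathbb C/2\pi i\mathbb Z$. A point of $\mathcal M$ has $\mathbf I^+$-level structures at $0$ and $\infty$, and a Higgs field $\varphi=\phi\,dw$ satisfying
$$\phi\in\psi_0+\mathfrak b+t\mathfrak g[[t]],\qquad \phi\in\psi_\infty+\mathfrak b^-+t^{-1}\mathfrak g[[t^{-1}]].\tag{2.1}$$

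Let $e_i$, $i\in\tilde I$, be root vectors for the simple roots and the lowest root. Their coroots satisfy a linear relation with positive coefficients, so we can scale them so that $\Lambda=\sum e_i$ commutes with $\Lambda^*$. After changing the framings by elements of $T$, we may assume
$$\Lambda_+:=\psi_\infty|_{t=1}\in\mathbb C^*\Lambda,\qquad \Lambda_-:=\psi_0|_{t=1}\in\mathbb C^*\Lambda^*.$$

By Kostant [Ko], the centralizer $\mathfrak h$ of $\Lambda$ is a Cartan subalgebra, on which $\kappa=\exp(2\pi i\rho^\vee/h)$ acts as a Coxeter element. It is $*$-stable, and $\mathfrak h^\kappa=0$.

**2.1.2. Equivariant functions.** Conjugation by $e^{w\rho^\vee/h}$ turns functions on ${\rm Cyl}$ into *equivariant* functions on $\mathbb C$, meaning $u(w+2\pi i)=\kappa u(w)\kappa^{-1}$. We regard them as sections of adjoint bundles of the flat $K$-bundle $\mathsf P$ with holonomy $\kappa$.

On the end $s\to\pm\infty$ put $z=e^{\mp w/h}$. Equivariant functions are single-valued in $z$. Condition (2.1) says that $z\phi$ is holomorphic at $z=0$ with value $\Lambda_\pm$. Convergent elements of $\mathbf I^+$ become equivariant holomorphic maps $g$ with $g(0)=1$.

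Fix a smooth equivariant $\phi_0$ equal to $\Lambda_\pm/z$ for $\pm s\ge1$.

**2.1.3. Configurations.** A *configuration* is a pair $\mathbb A=(A,\varphi)$ of a unitary connection on $\mathsf P$ and a Higgs field, not necessarily holomorphic. Put $\Phi=\varphi+\varphi^*$. Following [Hi], we view $\mathbb A$ as a translation-invariant connection on ${\rm Cyl}\times\mathbb R^2$, with covariant derivative
$$\nabla=(\nabla_{A,s},\ \nabla_{A,\theta},\ -i\,{\rm ad}\,\Phi_s,\ -i\,{\rm ad}\,\Phi_\theta).$$
Hitchin's equations say that it is anti-self-dual.

Configurations form a flat hyperkähler space. The holomorphic datum is $\bar\partial_A+\varphi$ for the complex structure $\mathsf I$, and $D=d_A+\Phi$ for $\mathsf J$. In either case the equations split into two:

- an integrability condition, namely $\bar\partial_A\varphi=0$ or $F_D=0$;
- a real equation, namely the Hermitian Yang–Mills equation on ${\rm Cyl}\times\mathbb R^2$.

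The reference configuration $\mathbb A_0=(d,\phi_0\,dw)$ is a solution on $|s|\ge1$. Let $\nabla^0$ be its covariant derivative and $F_0$ its curvature. For a $\mathfrak g$-valued section $u$ on an end, the component in $\mathfrak h^\perp$ is bounded by $C|z||\nabla^0u|$. The component in $\mathfrak h$ has frequencies in $\frac1h\mathbb Z\setminus\{0\}$. Hence
$$\int_{\{s\}\times S^1}|u|^2\le h^2\int_{\{s\}\times S^1}|\nabla^0u|^2\qquad(|s|\gg0).\tag{2.2}$$
On the ends, the components of $F_0$ are constant linear combinations of $\phi_0$ and $\phi_0^*$. Therefore
$$|[F_0,u]|\le C(|\nabla^0u|+|u|).\tag{2.3}$$

For $0<\delta\le1/(16h)$, let $H^k$ be the space of sections with $e^{\delta|s|}(\nabla^0)^ju\in L^2({\rm Cyl})$ for $j\le k$. Kato's inequality gives weighted embeddings $H^1\subset L^p$ for $2\le p<\infty$, and $H^2\subset C^0$. Thus multiplication is continuous on $H^1\times H^1\to H^0$, on $H^2\times H^1\to H^1$, and on $H^2\times H^2\to H^2$.

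From now on configurations lie in $\mathbb A_0+H^1$. The gauge group $\mathcal G$ consists of the $K$-valued gauge transformations $g$ with $g-1\in H^2$.

### 2.2. The quotient

**2.2.1. Lemma.** *For $\delta$ small enough, $\Delta_{\mathbb A}=\nabla^*\nabla:H^2\to H^0$ is an isomorphism on $\mathfrak g$-valued sections, for every configuration $\mathbb A$.*

*Proof.* Inequality (2.2) and Kato's inequality give $\|u\|_{L^2}\le C\|\nabla^0u\|_{L^2}$. Commuting derivatives and using (2.3) gives
$$\|(\nabla^0)^2u\|_{L^2}\le C\big(\|\Delta_{\mathbb A_0}u\|_{L^2}+\|\nabla^0u\|_{L^2}+\|u\|_{L^2}\big).\tag{2.4}$$
So $\Delta_{\mathbb A_0}$ is invertible for weight zero, and hence for small $\delta$.

The operator $\Delta_{\mathbb A}-\Delta_{\mathbb A_0}$ is compact, because $\mathbb A-\mathbb A_0$ is a limit of smooth compactly supported sections. Thus $\Delta_{\mathbb A}$ has index zero. An element of its kernel is parallel, so it has constant norm and vanishes. ∎

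**2.2.2. The space $\mathcal N$.** For any matrix-valued $v$ tending to $0$ at both ends, the weighted Hardy inequality gives $\|v\|_{H^0}\le C\|\nabla v\|_{H^0}$.

If a unitary $g$ carries $\mathbb A+a$ to $\mathbb A+a'$, then $\nabla g=ga-a'g$. Apply the inequality to $v=g-1$, and differentiate this equation once. It follows that such a $g$ lies in $\mathcal G$ as soon as it tends to $1$ at both ends, and that $\mathcal G$ acts freely and properly.

At a solution, the deformation operator $\mathcal D=d_{\mathbb A}^*\oplus d_{\mathbb A}^+$ satisfies $\mathcal D\mathcal D^*=\Delta_{\mathbb A}\otimes1$, up to normalization. Lemma 2.2.1 therefore gives Coulomb slices and surjectivity of $\mathcal D$. By hyperkähler reduction [Hi, §6],
$$\mathcal N=\{\text{solutions}\}/\mathcal G$$
is a Hausdorff Hilbert manifold. Its tangent spaces $\ker\mathcal D$ are quaternionic, and the $L^2$ metric has three closed Kähler forms. Each point has a smooth representative, by elliptic regularity.

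We will see that $\mathcal N$ is finite dimensional, so it is hyperkähler by [Hi, §6]. The center $Z(G)$ acts on $\mathcal N$ through gauge transformations that are constant and central on the negative end and trivial on the positive end.

### 2.3. Existence of solutions

**2.3.1. Definition.** Fix $\zeta\in\{\mathsf I,\mathsf J\}$. Two configurations are *$\zeta$-equivalent* if their holomorphic data are related by a complex gauge transformation tending to $1$ at both ends. A configuration is *good* if it is smooth and $\zeta$-integrable, and both $\mathbb A-\mathbb A_0$ and $\nabla^0(\mathbb A-\mathbb A_0)$ are $O(|z|)$.

**2.3.2. Proposition.**

1. *Two $\zeta$-equivalent solutions define the same point of $\mathcal N$.*
2. *Every good configuration is $\zeta$-equivalent to a solution.*
3. *A $\zeta$-holomorphic family of good configurations induces a $\zeta$-holomorphic map to $\mathcal N$. This map pulls back the holomorphic symplectic form to the one induced from $\mathbb A_0+H^1$.*

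*Proof.* (1) If $g$ relates two solutions, then ${\rm tr}(g^*g)$ is subharmonic by the Bochner formula. It tends to $N$ at the ends, so it is at most $N$. Since $\det g=1$, the transformation $g$ is unitary. Hence $g\in\mathcal G$.

(2) Let $\mathbb A$ be good. We seek a Hermitian $u\in H^2$ such that $e^{u/2}\cdot\mathbb A$ is a solution. Let $\mu$ be the suitably normalized real moment map of $\mathbb A$; it is $O(|z|)$. Pairing the equation with $u$ gives the standard identity [Si, §§3, 5]
$$-\tfrac12(\partial_s^2+\partial_\theta^2)|u|^2+e(u)=\langle\mu,u\rangle,\qquad e(u)=2\Big\langle\frac{e^{{\rm ad}\,u}-1}{{\rm ad}\,u}\,\bar\partial u,\bar\partial u\Big\rangle.\tag{2.5}$$
Here $\bar\partial$ is the $(0,1)$ part of $\nabla$ for $\zeta$, so that $2|\bar\partial u|^2=|\nabla u|^2$. Since $(e^x-1)/x\ge1/(1+|x|)$ and $[u,u]=0$, we have
$$e(u)\ge\frac{|\nabla u|^2}{1+2|u|},\qquad e(u)\ge\big|d|u|\big|^2.$$
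In particular $-(\partial_s^2+\partial_\theta^2)|u|\le|\mu|$ weakly.

As $\mathbb A$ is good, (2.2) holds for $\nabla$ with $2h$ in place of $h$. Consequently $\|u\|_{L^2}\le C\|\nabla u\|_{L^2}$ for compactly supported $u$.

*Step 1: a uniform bound.* Donaldson [Do, Theorem 1] solves the Dirichlet problem for the Hermitian Yang–Mills equation on any compact Kähler manifold with nonempty boundary. Apply this to $\{|s|\le R\}\times\mathbb R^2/\mathbb Z^2$ with boundary value $u=0$. The solution is translation invariant by uniqueness. It takes values in $i\,{\rm Lie}\,K$, since it is the limit of a heat flow that preserves this condition. Extend it by zero, and put $m=1+\sup|u|$.

Integrating (2.5) gives $\int e(u)\le Cm$. Therefore
$$\|d|u|\|_{L^2}\le Cm^{1/2},\qquad \|u\|_{L^2}\le C\|\nabla u\|_{L^2}\le Cm.$$
On every circle we obtain
$$\int_{\{s\}\times S^1}|u|^2\le2\|u\|_{L^2}\|d|u|\|_{L^2}\le Cm^{3/2}.$$
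The mean value inequality for the subsolution $|u|$ now gives $m\le C(1+m^{3/4})$. So $m$ is bounded independently of $R$.

A $C^0$ bound gives interior bounds on all derivatives [JW, Theorem C.1]. A subsequence thus converges as $R\to\infty$ to a smooth solution $u$ with $u,\nabla u\in L^2$. The mean value inequality shows that $u\to0$ at the ends.

*Step 2: exponential decay.* Let $\chi(s)$ be supported far out on an end, where $e(u)\ge\frac12|\nabla u|^2$. Let it equal $e^{\delta\min(|s|,n)}$ outside a fixed compact set. Multiply (2.5) by $\chi^2$ and integrate:
$$\tfrac12\|\chi\nabla u\|^2\le\|\chi\mu\|\,\|\chi u\|+2\delta\|\chi u\|\,\|\chi\nabla u\|+C.$$
Since $\|\chi u\|\le2h\|\chi\nabla u\|$ and $4h\delta\le\frac14$, these norms are bounded independently of $n$. Hence $u\in H^1$.

*Step 3: second derivatives.* As $u$ is bounded, the equation gives $|\Delta_{\mathbb A}u|\le C(|\mu|+|\nabla u|^2)$. Let $\chi$ now be a cutoff supported in an annulus $B=\{|s-n|\le2\}$. Integration by parts gives
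$$\|\chi\nabla u\|_{L^4}^2\le C\|u\|_{L^\infty(B)}\big(\|\chi^2\nabla^2u\|_{L^2}+\|\nabla u\|_{L^2(B)}\big).$$
Apply (2.4), which also holds for $\mathbb A$, to $\chi^2u$. For large $|n|$ the quadratic term is absorbed, and
$$\|\chi^2\nabla^2u\|_{L^2}\le C\big(\|\mu\|_{L^2(B)}+\|u\|_{L^2(B)}+\|\nabla u\|_{L^2(B)}\big),$$
with $C$ independent of $n$. Summing with weights gives $u\in H^2$.

(3) At a solution, the derivative of the real equation along Hermitian gauge directions is a multiple of $\Delta_{\mathbb A}$. Lemma 2.2.1 and the implicit function theorem give smooth dependence on parameters. Projection onto $\ker\mathcal D$ is $\zeta$-linear and kills complex gauge directions. On the integrable locus, the holomorphic symplectic form also kills these directions and is invariant under complex gauge transformations. Both assertions follow. ∎

**2.3.3. Lemma.** *If a connected complex manifold admits a $\zeta$-holomorphic bijection onto $\mathcal N$, then $\mathcal N$ is finite dimensional and the map is biholomorphic.*

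*Proof.* The charts of $\mathcal N$ are $\sigma$-compact, hence finite dimensional by Baire's theorem. Also $\mathcal N$ is connected. Injectivity and Sard's theorem show that the dimensions agree. A holomorphic bijection between complex manifolds of equal dimension is biholomorphic. ∎

### 2.4. The first complex structure

**2.4.1. Lemma.** *Let $\alpha$ be an equivariant $\mathfrak g$-valued $(0,1)$-form on an end, with $e^{\delta|s|}\alpha\in L^p$ for all finite $p\ge2$. Then on a small $z$-disc there is an equivariant $G$-valued $g\in W^{1,p}$, for some $p>2$, with $g(0)=1$ and $g(\bar\partial+\alpha)g^{-1}=\bar\partial$.*

*Proof.* If $(p-2)/h\le p\delta$, then $\alpha$ is in $L^p$ on the $z$-disc. After shrinking and rescaling the disc, it is small. The map $u\mapsto e^{-u}\bar\partial e^u$ sends equivariant $W^{1,p}$ functions vanishing at $0$ to equivariant $L^p$ forms. Its derivative at zero is surjective, so the implicit function theorem applies. ∎

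**2.4.2. Proposition.** *There is a $Z(G)$-equivariant biholomorphism $\mathcal M\to(\mathcal N,\mathsf I)$ preserving the invariant polynomials of $\phi$. It pulls back $\omega_{\mathsf J}+i\omega_{\mathsf K}$ to a nonzero multiple of $\omega_{\rm alg}$. The multiple does not depend on $\psi_0,\psi_\infty$.*

*Proof.* Take $m\in\mathcal M$. Since $\Lambda_\pm$ is regular semisimple, an equivariant holomorphic gauge transformation with $g(0)=1$ makes $\phi$ take values in $\mathfrak h$ near each pole. The constant term of $\phi$ then lies in $\mathfrak h^\kappa=0$, so $\phi=\phi_0+O(z)$.

Since $\pi_1(G)=0$, these two local frames extend to a smooth identification of the bundle with $\mathsf P_{\mathbb C}$. This gives a good configuration, unique up to $\mathsf I$-equivalence. Locally the choices can be made holomorphic in $m$, by cutting off logarithms of transition functions. Proposition 2.3.2 gives a holomorphic map $\mathcal M\to\mathcal N$.

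An $\mathsf I$-equivalence between two such configurations is holomorphic and bounded near $z=0$, with limit $1$. It therefore extends to an isomorphism of Higgs bundles with level structure. This proves injectivity.

Given a solution, apply Lemma 2.4.1 to $\bar\partial_A$. In the new gauge, $z\phi$ is holomorphic for $z\ne0$ and tends to $\Lambda_\pm$ in mean on annuli. So it extends with value $\Lambda_\pm$. By §2.1.2 and GAGA we obtain a point of $\mathcal M$, which proves surjectivity. Lemma 2.3.3 now applies.

We compare the forms on the dense chart $T^*T$ of [JY, Example 2.7.7]. A point $(a,p)\in T\times\mathfrak t$ gives the trivial bundle with
$$\phi_m=\psi_0+p+{\rm Ad}(a^{-1})\psi_\infty.$$
Its good representative is $g\cdot(\bar\partial+\varphi_m)$. Here $g=n_0\in\mathbf I_0^+$ near $0$, and $g=n_\infty a$ with $n_\infty\in\mathbf I^+_\infty$ near $\infty$.

Up to a universal constant, $\omega_{\mathsf J}+i\omega_{\mathsf K}$ is the differential of the one-form
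$$\int{\rm tr}(\varphi\wedge\dot A^{0,1})=\pm2\pi i\sum_{0,\infty}{\rm Res}\ {\rm tr}(\varphi_m\,g^{-1}\dot g).$$
By (2.1), the terms involving $\dot n_0$ and $\dot n_\infty$ are the differentials of the additive characters $\psi_0(n_0)$ and $\psi_\infty(n_\infty)$. The remaining term is $\pm2\pi i\,{\rm tr}(p\,a^{-1}\dot a)$, a multiple of the tautological form on $T^*T$. ∎

Scaling $\phi$, $\psi_0$ and $\psi_\infty$ by a common constant scales $\omega_{\rm alg}$ by that constant. Composing with this isomorphism, we arrange that $\omega_{\mathsf J}+i\omega_{\mathsf K}=\omega_{\rm alg}$.

## 3. Stokes data and the regular centralizer

In this section we identify $(\mathcal N,\mathsf J)$ with $X$ and compute the monodromy needed in §5.

### 3.1. Canonical frames

On the ends, $\phi_0\,dw=dQ$ with $Q=\pm h\Lambda_\pm/z$. Put $\xi=Q+Q^*$, so that $D_0=d+d\xi$ there.

Multiply $\Lambda$ by a phase so that $i\Lambda-i\Lambda^*$ is regular. This element defines a positive system for $\mathfrak h$, with opposite maximal unipotent subgroups $U$ and $U^-$. Choose $\theta_\pm\in\mathbb R$ so that, on the corresponding end, $\xi$ is a positive multiple of
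$$e^{i(\theta-\theta_\pm)/h}\Lambda+e^{-i(\theta-\theta_\pm)/h}\Lambda^*.$$
Thus $\xi$ is regular dominant on the ray $\theta=\theta_\pm+\pi h/2$, and regular antidominant on the ray $\theta=\theta_\pm-\pi h/2$.

**3.1.1. Lemma** (cf. [GH1]). *The variety $\Sigma=U\kappa\cap\kappa U^-$ is a Steinberg section.*

*Proof.* Along a $\kappa$-orbit of roots $\gamma$, the numbers $\gamma(\Lambda)$ form a regular $h$-gon centered at zero. The positive roots are those in a fixed open half-plane. So each orbit contains exactly one positive root whose image under $\kappa^{-1}$ is negative.

There are $rh$ roots, so $\kappa$ has length $r$. It has no fixed vector, so a reduced word uses every simple reflection. It is therefore a product of all the simple reflections, each taken once, and $\Sigma$ is the section of [St]. ∎

**3.1.2. Definition.** Let $D$ be a flat connection on $\mathsf P_{\mathbb C}$. A flat frame $Y_\pm:\mathbb C\to G$ is *canonical* if $Y_\pm e^\xi\to1$ as $s\to\pm\infty$, uniformly for $|\theta-\theta_\pm|\le\pi h/2$.

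**3.1.3. Lemma.** *Every smooth solution has canonical frames. For any flat connection, canonical frames are unique when they exist, and the equations*
$$Y_\pm(w+2\pi i)\,x=\kappa Y_\pm(w),\qquad Y_+=Y_-\,y$$
*define a point $(x,y)\in X$. Two flat connections with canonical frames are $\mathsf J$-equivalent exactly when they give the same point.*

*Proof.* The unitary gauge transformation $g_1=e^{Q^*-Q}$ takes $D_0$ to $d+2dQ$. Apply $g_1$ to a solution, and then apply a transformation $g$ from Lemma 2.4.1. We obtain a connection $d+B\,dw$. By flatness $B$ is holomorphic, and $zB\to2\Lambda_\pm$ in mean on annuli. Thus the connection has a double pole in $z$, with regular semisimple leading term.

We use Boalch's theorem [Bo, §2]. Such a connection has a unique formal type $d+2dQ+\Theta\,dz/z$, with $\Theta\in\mathfrak h$. The formal isomorphism with this type is realized holomorphically on each supersector.

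Uniqueness forces $\Theta\in\mathfrak h^\kappa=0$. Our regularity assumption means that the closed half-plane $|\theta-\theta_\pm|\le\pi h/2$ lies in a supersector. There we obtain a flat frame $Fe^{-2Q}$ with $F\to1$. The frame $g_1^{-1}g^{-1}Fe^{-2Q}$ is canonical, because $g_1$ is unitary.

If $Y$ and $YS$ are both canonical, then $e^{-\xi}Se^\xi\to1$ on the two boundary rays. Hence $S\in U\cap U^-=\{1\}$.

Next, $\kappa Y_\pm(w-2\pi i)\kappa^{-1}$ is a flat frame, so it equals $Y_\pm S_\pm$ for a constant $S_\pm$. It has the canonical asymptotics on the range shifted by $2\pi$. The two ranges overlap because $h\ge2$. Comparing on the boundary rays of the overlap gives $S_\pm\in U\cap\kappa U^-\kappa^{-1}$.

Therefore $x_\pm=S_\pm\kappa$ lies in $\Sigma$ and satisfies the first displayed equation. We also have $x_-y=yx_+$. Conjugate elements of $\Sigma$ are equal, so $x_+=x_-$.

A $\mathsf J$-equivalence preserves canonical frames. Conversely, if $D$ and $D'$ give the same point, then $Y'_+Y_+^{-1}=Y'_-Y_-^{-1}$ is an equivariant gauge transformation tending to $1$ at both ends. ∎

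### 3.2. The second complex structure

**3.2.1. Proposition.** *There is a $Z(G)$-equivariant biholomorphism $X\to(\mathcal N,\mathsf J)$, where $Z(G)$ acts on $X$ by translating $y$.*

*Proof.* We construct a good connection with prescribed invariants $(x,y)$. Write $x=S\kappa$. Let $\chi$ increase from $0$ to $1$ in a small interval around $\pi$. On each end put
$$Y_\pm=e^{-\xi}\exp\big(-\chi(\theta-\theta_\pm)\log S\big)\qquad(0\le\theta-\theta_\pm\le2\pi).$$
Extend smoothly to all $\theta$ by the rule $Y_\pm(w+2\pi i)x=\kappa Y_\pm(w)$.

The roots occurring in $\kappa^nS\kappa^{-n}$ are positive on $\xi$ for
$$|\theta-\theta_\pm-(2n+1)\pi|\le\pi h/2-\pi,$$
and slightly beyond this range. Hence $Y_\pm$ has the canonical asymptotics. Moreover, the connection $d-dY_\pm Y_\pm^{-1}$ differs from $D_0$ by $O(e^{-1/(C|z|)})$, together with all derivatives.

Both $Y_-$ and $Y_+y^{-1}$ satisfy the same periodicity rule. Since $\pi_1(G)=0$, they extend to one smooth map $Y:\mathbb C\to G$ satisfying that rule. Locally the extension can be chosen holomorphic in $(x,y)$. Then $d-dY\,Y^{-1}$ is good and has invariants $(x,y)$.

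Proposition 2.3.2 gives a holomorphic map $X\to\mathcal N$. It is bijective by Lemma 3.1.3, so Lemma 2.3.3 applies. Equivariance follows from the definition of $y$. ∎

### 3.3. The Dehn twist

For $\tau\in[0,1]$, put $\psi_0^\tau(t)=\psi_0(e^{2\pi i\tau}t)$. This loop turns the coefficient of the affine root $\alpha_0$ once around the origin and fixes the other coefficients.

**3.3.1. Lemma.** *Under $\mathcal M\cong X$, the monodromy of this loop on cohomology is induced by $(x,y)\mapsto(x,yx^{\pm1})$.*

*Proof.* Let $\chi(s)$ equal $1$ for $s\le-1$ and $0$ for $s\ge1$. Define a bundle automorphism $R_\tau$ by
$$R_\tau^*Y(w)=\kappa^{-\tau\chi(s)}Y\big(w+2\pi i\tau\chi(s)\big).$$
It carries the model on the ends for $\psi_0$ to the model for $\psi^\tau_0$. It therefore identifies the corresponding spaces of connections $D$, preserving flatness, goodness and $\mathsf J$-equivalence.

Under this identification, Hitchin's equations depend smoothly on $\tau$, through a conformal structure that changes only on a compact set. Lemma 2.2.1 and the implicit function theorem show that the spaces $\mathcal N_\tau$ form a smooth family. They also show that the identifications $\mathcal M(\psi_0^\tau,\psi_\infty)\cong\mathcal N_\tau\cong X$ are smooth in $\tau$, where the second uses $R_\tau^*D$. This trivializes the family.

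For $\tau=1$, the canonical frames of $R_1^*D$ are $(R_1^*Y_-)x$ and $R_1^*Y_+$. So $y$ is replaced by $x^{-1}y$. ∎

## 4. A proper Kähler potential

In this section we prove Theorem 1.2.4(3). The energy $\int|\Phi|^2$ diverges, and we renormalize it using the flatness equation.

### 4.1. The renormalized energy

Write $D=D_0+\alpha$. Then $\alpha$ is a $\mathsf J$-holomorphic coordinate, with Hermitian part $\Phi_1=\Phi-\Phi_0$.

Choose a smooth Hermitian section $\xi'$ equal to $-i(Q-Q^*)$ on the ends. The form $\sigma=*\Phi_0-d\xi'$ has compact support. Define
$$\Xi(\alpha)=\int{\rm tr}(\alpha\wedge\sigma)-\int{\rm tr}\Big(\xi'\big(F_{D_0}+[\Phi_0\wedge\alpha]+\alpha\wedge\alpha\big)\Big).$$
On the ends, $F_{D_0}=0$ and $[\xi',\Phi_0]=0$. The remaining integrand is bounded by $C|[\xi',\alpha]||\alpha|\le C|\nabla^0\alpha||\alpha|$. So $\Xi$ is a continuous holomorphic polynomial on $H^1$. Put
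$$E=\|\Phi_1\|^2_{L^2}+2\operatorname{Re}\Xi.$$

For flat $D$, we have $F_{D_0}+[\Phi_0\wedge\alpha]+\alpha\wedge\alpha=-d\alpha$. Stokes' theorem then gives
$$E=\lim_{R\to\infty}\left(\int_{|s|\le R}\big(|\Phi|^2-|\Phi_0|^2\big)+2\int_{\partial\{|s|\le R\}}{\rm tr}(\xi'\Phi_1)\right).\tag{4.1}$$

**4.1.1. Lemma.** *The function $E$ descends to a $Z(G)$-invariant function on $\mathcal N$, and $dd^c_{\mathsf J}E$ is a positive multiple of $\omega_{\mathsf J}$.*

*Proof.* The second assertion holds on $\mathbb A_0+H^1$, because it holds for $\|\Phi_1\|^2$ and $\operatorname{Re}\Xi$ is pluriharmonic.

By (4.1), on flat connections $E$ is invariant under unitary gauge transformations that are constant and central near each end. By density and continuity it is $\mathcal G$-invariant.

Its variation along a compactly supported Hermitian gauge direction $v$ is a multiple of $\int{\rm tr}(v\,d_A^*\Phi)$. This vanishes at solutions, and by density the same holds for all Hermitian $v\in H^2$.

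Thus, on the space of solutions, $d^c_{\mathsf J}E$ kills the gauge directions. As $\mathsf J$ preserves $\ker\mathcal D$, this form is the pullback of $d^c_{\mathsf J}E$ on $\mathcal N$. Taking differentials proves the lemma. ∎

### 4.2. Properness

Let $f_1,\dots,f_r$ be the basic invariants of $\mathfrak g$, of degrees $2=d_1\le\dots\le d_r=h$. The Hitchin coordinates $b_i$ are defined by [JY, §2.2]
$$f_i(\phi)=b_i\quad(i<r),\qquad f_r(\phi)=a_0t^{-1}+b_r+a_\infty t.$$
Put $\ell=1+\max_i|b_i|^{1/d_i}$.

**4.2.1. Proposition.** *There is a constant $C$ such that $E\ge C^{-1}\ell^2\log\ell-C\ell^2$ on $\mathcal N$. In particular, $E$ is proper and bounded below.*

*Proof.* We estimate the two terms of (4.1), using $|\Phi|^2=4|\phi|^2$. On either end, for $\ell|z|\le1$,
$$f_i(z\phi)=f_i(\Lambda_\pm)+O(\ell^2|z|^2).\tag{4.2}$$

*The region far out.* The map $(f_i):\mathfrak h\to\mathbb C^r$ is locally invertible at $\Lambda_\pm$. Put $R_1=h\log(C_1\ell)$, with $C_1$ a large constant. By (4.2), for $|s|\ge R_1$ there is a holomorphic equivariant function $\lambda(z)\in\mathfrak h$ with the same invariants as $z\phi$. It extends across $z=0$ with value $\Lambda_\pm$.

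Schur's inequality gives $|z\phi|\ge|\lambda|$. The mean of $|\lambda|^2$ on each circle is at least $|\Lambda_\pm|^2$. So this region contributes nonnegatively to the first term of (4.1).

*The middle region.* We have $\int_{|s|\le R_1}|\phi_0|^2\le C\ell^2$. If $\ell$ is large and $|s|\le\frac h2\log\ell$, then $|a_0t^{-1}+a_\infty t|\le C\ell^{h/2}$. Hence
$$|\phi|\ge C^{-1}\max_i|f_i(\phi)|^{1/d_i}\ge C^{-1}\ell$$
there, after enlarging $C$. The first term of (4.1) is therefore at least $C^{-1}\ell^2\log\ell-C\ell^2$.

*The boundary term.* Put $\beta=\phi-\phi_0$, and let $\beta'$ be its component in $\mathfrak h$. The differential of $(f_i)$ at $\Lambda_\pm$ kills $\mathfrak h^\perp$ and is invertible on $\mathfrak h$. Taylor expansion in (4.2) gives
$$|z\beta'|\le C\big(\ell^2|z|^2+|z\beta|^2\big)$$
when $|z\beta|\le1$. The same inequality is immediate when $|z\beta|\ge1$.

Since $\xi'\in\mathfrak h$ and $|\xi'|\le C/|z|$, the boundary integrand is bounded by $C(\ell^2+|\beta|^2)$. Finally $\int_{|s|=R}|\beta|^2\to0$, because $\beta\in H^1$. This proves the inequality.

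Properness follows because the Hitchin map is proper [JY, Theorem 2.4.2]. ∎

## 5. Cohomology and P=W for $\mathcal M_G$

In this section we compute both filtrations on the eigenspaces of a monodromy action. Cohomology has complex coefficients. This section is not needed for the Mirror Theorem.

### 5.1. Varying the leading term

Fix $\psi_\infty$, and let $\psi_0$ range over the space $V=\mathbb C^{\tilde I}$ of all linear forms, generic or not. The same moduli problem gives a family $\widetilde{\mathcal M}\to V$. The torus $T$ acts by changing the framing at $0$. Put $\mathcal Y=\widetilde{\mathcal M}/T$. We have maps
$$[V/T]\xleftarrow{\ p\ }\mathcal Y\xrightarrow{\ F=(f,q)\ }\mathcal A\times\mathbb A^1,\qquad q=a_0(\psi_0).$$

The space $\mathcal Y$ is a $Z(G)$-torsor over the locus with fixed $a_\infty\ne0$ in the stack $\mathcal M_G^\flat$ of [JY, §2.3]. The proofs of [JY, Theorems 2.4.1 and 2.4.2] need genericity at only one pole. They show that $p$ is smooth and $F$ is proper.

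Let $u\in\mathbb G_m$ scale $\phi$ by $u^2$, substitute $u^{-2h}t$ for $t$, and change the framing at $\infty$ by $(2\rho^\vee)(u^{-1})$. This fixes $\psi_\infty$. It acts on $\mathcal A\times\mathbb A^1$ with positive weights $2d_1,\dots,2d_r,4h$. In particular, the family over $q\ne0$ becomes trivial after a finite cover.

Let $V^\circ=\{q\ne0\}$, and let $\epsilon_i$ be the basis of $\mathbb Z^{\tilde I}$. The group
$$\Gamma=\pi_1[V^\circ/T]=\mathbb Z^{\tilde I}/\mathbb X_*(T)=Z(G)\times\mathbb Z\epsilon_0$$
acts on $H^*(\mathcal M)$ through a finite quotient and preserves $P_\bullet$. For a character $c$ of $\Gamma$, write $H^*_{[c]}$ for the eigenspace. Put $J(c)=\{i:c(\epsilon_i)\ne1\}$ and $k=k(c)=|J(c)|$.

For $J\subsetneq\tilde I$, the pseudo-Levi subgroup $L_J$ satisfies
$$\pi_0Z(L_J)=\Gamma/\langle\epsilon_i:i\notin J\rangle.\tag{5.1}$$
Thus $c$ factors through this group exactly when $J\supset J(c)$.

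**5.1.1. Lemma.** *The space $H^n_{[c]}$ is a line for $n=2k,2k+2,\dots,2r$, and is zero otherwise.*

*Proof.* By [JY, Lemma 2.7.9 and Remark 2.7.10], $\mathcal M$ has strata $\mathcal W_J\times\mathbb A^r$, where
$$\mathcal W_J=\{\dot w\in w_JT:{\rm Ad}(\dot w)\psi_{0,J}=-\psi_{\infty,J}\}$$
is a $Z(L_J)$-torsor. This formula shows that $\Gamma$ acts on its cohomology by translation, through (5.1). The weight polynomial of the $c$-part of compactly supported cohomology is therefore
$$\sum_{J(c)\subset J\subsetneq\tilde I}\mathbb L^r(\mathbb L-1)^{r-|J|}=\mathbb L^r(1+\mathbb L+\dots+\mathbb L^{r-k}).$$
The cohomology is pure [JY, Corollary 4.2.6]. Poincaré duality finishes the proof. ∎

### 5.2. The perverse filtration

Let $\mathcal L$ be the rank one local system on $\mathcal Y|_{q\ne0}$ pulled back from $[V^\circ/T]$, with monodromy $c^{-1}$. Put $\mathcal K=RF_*\mathcal L$. Let $j$ and $\iota$ be the inclusions of $\mathcal A\times\mathbb G_m$ and $\mathcal A\times\{0\}$ in $\mathcal A\times\mathbb A^1$.

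**5.2.1. Lemma.** *The support of $\iota^*Rj_*\mathcal K$ has dimension at most $r-k$.*

*Proof.* By proper base change, the stalk at $a\in\mathcal A$ is the cohomology of $F^{-1}(a,0)$ with coefficients in the direct image extension of $\mathcal L$. By smooth base change, that extension is pulled back from $[V/T]$.

For $J\subsetneq\tilde I$, let $V_J\subset V$ be the orbit whose nonzero coordinates are indexed by $J$. Then $[V_J/T]=BZ(L_J)$. On this stratum the extension vanishes unless $J\supset J(c)$. In that case its cohomology sheaves are sums of the local system defined by $c^{-1}$ through (5.1).

We determine the fiber $\widetilde{\mathcal M}_\psi$ for $\psi\in V_J$. Suppose that a point has underlying bundle of type $w\in W_{\rm aff}$. The two characters must agree on $\mathbf I_0^+\cap{}^w\mathbf I_\infty^+$. Since $\psi_\infty$ is generic, whenever $w\alpha_i<0$ we have $-w\alpha_i=\alpha_{i'}$ for some $i'\in J$. As in [JY, Lemma 2.6.4], this forces $w$ to be the longest element for a subset of $J$.

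The computation in [JY, Proposition 2.7.2] now identifies the whole fiber with $\mathcal T_{L_J}$. This is a torsor over $\mathfrak t/W_J$ for the Lie algebra regular centralizer of $L_J$, and $Z(L_J)$ acts by translation.

In the notation of that computation, $\varphi_0^J=0$. Thus the Higgs field lies in a parahoric subalgebra and has the same invariants at $t=0$ as its Levi component. The Hitchin map is therefore the composite
$$\mathcal T_{L_J}\to\mathfrak t/W_J\to\mathfrak t/W=\mathcal A.$$

Consequently, the part of $F^{-1}(a,0)$ over $V_J$ is a finite disjoint union of spaces
$$\big(Z(M)/Z(L_J)\big)\times(\text{affine space}).$$
Here $M$ is the centralizer in $L_J$ of some lift $\tilde a\in\mathfrak t$ of $a$. It is $W_J$-conjugate to $L_{J'}$ for some $J'\subset J$.

A nontrivial rank one local system on a torus has no compactly supported cohomology. So such a piece contributes only if $c$ factors through $\pi_0Z(L_{J'})$, that is, only if $J'\supset J(c)$. Then $k$ linearly independent roots vanish on $\tilde a$. This confines $a$ to a subvariety of dimension at most $r-k$. ∎

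Let $\eta\in H^2(\mathcal M)$ be the pullback of an ample class on the toric variety $\mathbb P$ of [JY, §2.8]. It is $\Gamma$-invariant. It is $f$-ample because $\mathcal M\to\mathcal A\times\mathbb P$ is finite [JY, Proposition 2.8.4].

**5.2.2. Proposition.** *Suppose $k\le r$, and let $v_c$ span $H^{2k}_{[c]}$. For $0\le m\le r-k$, the class $\eta^mv_c$ is nonzero and has perversity exactly $k+2m$.*

*Proof.* By the decomposition theorem [BBD],
$$\mathcal K\simeq\bigoplus_i\mathcal P_i[-i-r-1]$$
with $\mathcal P_i$ perverse. Each $\mathcal P_i$ is monodromic for our $\mathbb G_m$-action.

The space ${\rm Gr}^P_iH^n_{[c]}$ is the monodromy-invariant part of $H^{n-i-r-1}(\mathcal A,\mathcal P_i|_{q=1})$. By the Wang sequence, it is a quotient of $H^{n-i-r-1}(\mathcal A\times\mathbb G_m,\mathcal P_i)$. The contraction principle gives
$$R\Gamma(\mathcal A\times\mathbb G_m,\mathcal P_i)=R\Gamma(\mathcal A,\iota^*Rj_*\mathcal P_i),$$
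since both sides are the stalk of $Rj_*\mathcal P_i$ at the origin.

The complex $\iota^*Rj_*\mathcal P_i$ has perverse degrees $-1$ and $0$. By Lemma 5.2.1, its ordinary cohomology sheaves lie in degrees at least $-(r-k)-1$. Hence
$${\rm Gr}^P_iH^n_{[c]}\ne0\quad\Longrightarrow\quad i\le n-k.$$

In particular, $v_c$ has perversity $i\le k$. By relative hard Lefschetz, $\eta^{r-i}v_c$ is nonzero in ${\rm Gr}^P_{2r-i}$. Its degree is $2r+2(k-i)$, and cohomology vanishes above degree $2r$. Thus $i=k$. The intermediate powers are then nonzero in ${\rm Gr}^P_{k+2m}$. ∎

### 5.3. The weight filtration

Let $\pi:X\to\Sigma$ be the projection. By Proposition 3.2.1 and Lemma 3.3.1, $\Gamma$ acts on $H^*(X)$ through translations by sections of the smooth commutative group scheme $\pi$. The sections are the elements of $Z(G)$ and the powers of $x$. In particular, $\Gamma$ preserves the weight filtration.

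**5.3.1. Lemma** (cf. [So]). *The map $\Gamma\to\pi_0(X_a)$ is surjective for every $a\in\Sigma$.*

*Proof.* Conjugate the semisimple part of $a$ to $\exp(2\pi i\nu)\in T$. We can choose $\nu$ so that the affine roots vanishing at $\nu$ have a basis $\{\alpha_i\}_{i\in J}$ of affine simple roots. Then $X_a$ is the product of $Z(L_J)$ and a connected unipotent group.

A character of $\pi_0Z(L_J)$ is represented by a weight $\lambda=\sum_{i\in J}m_i\bar\alpha_i$, where $m_i\in\mathbb Q$ and $\bar\alpha_i$ is the linear part of $\alpha_i$. Suppose it kills $Z(G)$ and $\exp(2\pi i\nu)$. Then $\lambda$ is in the root lattice and $\lambda(\nu)\in\mathbb Z$.

So the affine function $\sum m_i\alpha_i=\lambda-\lambda(\nu)$ lies in the affine root lattice. All $m_i$ are therefore integers, and the character is trivial. ∎

**5.3.2. Proposition.** *For $0\le m\le r-k$, the class $\eta^mv_c\in H^*(X)$ has weight $2k+4m$.*

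*Proof.* Let $\Sigma_c$ be the set of $a$ for which $c$ factors through $\pi_0(X_a)$. It is closed, since the locus where a section lies in the identity component is open. It is also equal to $\Sigma_{c^{-1}}$.

Outside $\Sigma_c$, the characters $c^{\pm1}$ do not occur in the stalks of $R\pi_!\mathbb C$. Their parts of $H_c^*(X)$ can thus be computed on $\pi^{-1}(\Sigma_c)$.

By Lemma 5.3.1, $\Gamma$ permutes transitively the irreducible components of $\pi^{-1}(\Sigma')$, for each component $\Sigma'$ of $\Sigma_c$. The character $c$ is trivial on the stabilizers. Hence $c^{\pm1}$ occur in the top compactly supported cohomology of $\pi^{-1}(\Sigma_c)$, which is pure. By duality, the lowest nonzero degree of $H^*_{[c]}$ is pure. So $v_c$ has weight $2k$.

The construction of [JY, §7.1] gives a morphism $X\to(T\times T)/W$. Over the regular semisimple locus it is the open inclusion of $(T^{\rm rs}\times T)/W$. The invariant form defines a $W$-invariant class of weight $4$ in $H^1(T)\otimes H^1(T)$, whose restriction to $T^{\rm rs}\times T$ is nonzero. Thus $H^2(X)$ contains a class of weight $4$.

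We have just seen that $H^2_{[c]}$ has weight $2$ for every $c\ne1$. So the invariant line, spanned by $\eta$, has weight $4$.

Cup product with $\eta$ is therefore a morphism of mixed Hodge structures $H^n\to H^{n+2}(2)$. It is strict and commutes with $\Gamma$. By Proposition 5.2.2, it is bijective between consecutive eigenlines. This proves the claim. ∎

Both filtrations are $\Gamma$-stable. Lemma 5.1.1 and Propositions 5.2.2 and 5.3.2 therefore prove Theorem 1.2.6 for almost simple, simply connected $G$.

## 6. Proof of the Mirror Theorem 1.2.2

In this section we pass to general $G$ and compare the Liouville structures on $\mathcal M_G^\circ$ and $X_G$.

### 6.1. Comparison of wrapped categories

**6.1.1. Proposition.** *Let $X$ be a smooth affine variety with $H^1(X,\mathbb R)=0$. Let $E$ be an exhausting strictly plurisubharmonic function on $X$. Suppose that $dd^cE$ has a primitive $\vartheta$ making $X$ a complete Liouville manifold of finite type, Weinstein up to deformation. Then $\mathcal W(X,\vartheta)$ is equivalent to the wrapped category of the affine variety $X$, with the same grading and orientation data.*

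*Proof.* Let $\varrho$ be the squared norm in an affine embedding. We first construct compact domains $U_1\Subset U_2\Subset U_3\Subset U_4$ and a strictly plurisubharmonic function $\Psi$ with these properties:

- $U_1$ and $U_3$ are Liouville domains for $\vartheta$, with completion $(X,\vartheta)$;
- $U_2$ and $U_4$ are sublevel sets of $\varrho$ containing all its critical points;
- near $\partial U_n$, up to an additive constant, $\Psi$ is a positive multiple of $E$ for odd $n$, and of $\varrho$ for even $n$.

Start with $\Psi=E$ and any choice of $U_1$. Choose $b>\max_{U_1}\varrho$. For large $C$, the function $C(\varrho-b)$ is less than $\Psi-1$ near $U_1$ and greater than $\Psi+1$ along $\{\varrho=b+1\}$. Replace $\Psi$ by the regularized maximum of the two functions on $\{\varrho\le b+1\}$, and by $C(\varrho-b)$ outside. Choose $U_2$ to contain this region in its interior. Repeat, alternating the roles of $E$ and $\varrho$.

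The form $\vartheta-d^cE$ is exact. By cutting off a primitive of it, we obtain a primitive $\lambda$ of $dd^c\Psi$ with the following property. Near $\partial U_n$ it equals $C_n\vartheta$ for odd $n$, and $C_nd^c\varrho$ for even $n$, with $C_n>0$. Hence all $U_n$ are Liouville subdomains of $(U_4,\lambda)$.

Convex combinations of Kähler forms are Kähler. Linear interpolation from $\lambda$ to $C_3\vartheta$ on $U_3$ therefore deforms the pair $U_1\subset U_3$ to a trivial inclusion. This deformation is constant near $\partial U_3$, so it extends to $U_4$. Similarly, interpolation to $C_4d^c\varrho$ deforms $U_2\subset U_4$ to a trivial inclusion.

Consider the partially wrapped categories
$$\mathcal W_n=\mathcal W\big(\widehat U_4\times\mathbb C_{\operatorname{Re}\ge0},\ U_n\times\{\infty\}\big).$$
We use two facts from [GPS]:

1. If $U_n$ is Weinstein up to deformation, the natural functor $\mathcal W(\widehat U_n)\to\mathcal W_n$ is an equivalence of split-closed categories. This underlies the construction of Viterbo restriction in [GPS, §11]; see also [Sy, §2].
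2. Shrinking a stop induces a functor, compatibly with composition. For an inclusion of Liouville hypersurfaces that deforms to a trivial inclusion, this functor is an equivalence. This follows from deformation invariance and the equivalence between stopping at a hypersurface and at its core [GPS, §1.1].

In the sequence
$$\mathcal W_4\to\mathcal W_3\to\mathcal W_2\to\mathcal W_1,$$
both composites of two consecutive functors are equivalences, by (2). Hence all three functors are equivalences. By (1) and the deformations above, $\mathcal W_1\simeq\mathcal W(X,\vartheta)$, while $\mathcal W_2$ is the wrapped category of the affine variety.

All the symplectic forms used are compatible with one complex structure. The grading and orientation data are therefore carried along unchanged. ∎

### 6.2. Semisimple groups

Write $G=(\prod_jG_j)/Z'$, with each $G_j$ almost simple and simply connected, and $Z'$ central. By [JY, §2.1.10] and the definition of $X_G$,
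$$\mathcal M_G^\circ=\Big(\prod_j\mathcal M_{G_j}\Big)\Big/Z',\qquad X_G=\Big(\prod_jX_{G_j}\Big)\Big/Z',$$
and both actions are free.

Propositions 2.4.2, 3.2.1 and 4.2.1, together with Lemma 4.1.1, give Theorem 1.2.4 for each factor, equivariantly for its center. Taking products and quotients proves it for $G$. Theorem 1.2.6 follows from §5 by the Künneth formula and by taking $Z'$-invariants.

Now let $\vartheta$ be a Liouville form of Jin and Yun on $\mathcal M_G^\circ$. It is complete, of finite type, and Weinstein up to deformation [JY, Theorem 5.6.3]. By Theorem 1.2.4,
$$d\vartheta=\operatorname{Re}\omega_{\rm alg}=dd^c_{\mathsf J}E,$$
with $E$ exhausting on $X_G$. Also $H^1(X_G,\mathbb R)=0$, by Lemma 5.1.1 or directly by [JY, Corollary 4.2.6].

We give $X_G$ the grading and orientation data used in [JY]. Proposition 6.1.1 and Theorem 1.1.1 then give
$$\mathcal W(X_G)\simeq\mathcal W(\mathcal M_G^\circ)\simeq{\rm Coh}(J^{G^{\vee,\rm ad}}_{G^\vee}).$$
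This proves Theorem 1.2.2(1).

### 6.3. The other components

Let $G$ be reductive. The components $\mathcal M_G^\omega$ are indexed by $\omega\in\pi_1(G)=\mathbb X^*(Z(G^\vee))$.

Choose a lift $\dot\omega\in G(\!(t)\!)$ normalizing $\mathbf I_0$. It normalizes $\mathbf I_0^+$ and permutes the affine simple root spaces. Modification by $\dot\omega$ at $0$ thus gives a symplectic isomorphism
$$\mathcal M_G^\omega(\psi_0,\psi_\infty)\cong\mathcal M_G^\circ(\psi_0',\psi_\infty),$$
with $\psi_0'$ generic. We transport the Liouville structure of [JY] along it. For semisimple $G$, Proposition 6.1.1 shows that the resulting category does not depend on this choice.

By Theorem 1.1.1, $\mathcal W(\mathcal M_G)=\bigoplus_\omega\mathcal W(\mathcal M_G^\omega)$ is a sum of copies of ${\rm Coh}(J^{G^{\vee,\rm ad}}_{G^\vee})$, indexed by $\omega$.

The stack $\mathcal C_{G^\vee}$ is a $Z(G^\vee)$-gerbe over $J^{G^{\vee,\rm ad}}_{G^\vee}$ [JY, Corollary 3.3.6]. Its coherent sheaves therefore split by central character $\omega$.

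The Borel reduction on one Stokes sector gives a map $\mathcal C_{G^\vee}\to BT^\vee$. Every character of $Z(G^\vee)$ extends to $T^\vee$, so there is a line bundle of each central character. Tensoring with these line bundles identifies every summand with ${\rm Coh}(J^{G^{\vee,\rm ad}}_{G^\vee})$. This proves Theorem 1.2.2(2). ∎
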